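# Diffusion approximation for the actions of nearly integrable systems under exponentially weak noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an analytic Hamiltonian system that differs by $\mu$ from a steep integrable one and is subject to fast oscillating or white noise of intensity $\varepsilon$. We prove that, on the time scale $1/\varepsilon$, the actions converge to the diffusion obtained by averaging over the tori of the integrable system whenever $\mu\le|\log\varepsilon|^{-A}$, for a suitable $A$. For quasi-convex systems with $n$ degrees of freedom every $A>2n$ will do. The noise may be arbitrarily degenerate if the initial distribution has a bounded density; under Hörmander's condition every initial point is allowed. For quasi-convex systems with three degrees of freedom, non-zero frequency vector and bounded initial density we find the exact exponent: every $A>2$ works, while at $\mu=C|\log\varepsilon|^{-2}$ Arnold diffusion can destroy the approximation. The main tool is a family of global approximate first integrals that are close to the actions in a Sobolev norm.

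**Key words**: averaging principle, diffusion approximation, Nekhoroshev's theorem, resonances, Arnold diffusion.

**AMS subject classification**: 37J40, 60H10, 60F17.

## 0. Introduction.

Let $x=(I,\varphi)\in\mathbb R^n\times\mathbb T^n$ be action-angle coordinates, and consider the equation
$$\dot\xi(t)=\overline\nabla H\bigl(\xi(t)\bigr)+\alpha\bigl(\xi(t),w(t/\varepsilon)\bigr),\qquad H(x)=h(I)+f(I,\varphi).\tag{0.1}$$
Here $\overline\nabla H=(-\partial_\varphi H,\partial_IH)$, $w$ is a Wiener process on a torus, and $\alpha(x,\cdot)$ has mean zero. Suppose first that $f=0$. Freidlin and Wentzell [9] proved that, if the resonance set is small and the noise is non-degenerate, then $I(t/\varepsilon)$ converges to a diffusion process whose coefficients are averages over the tori. White noise is treated in [8], and one degree of freedom with saddle points in [19].

A physical system is usually only close to an integrable one, and the size $\mu$ of $f$ is often far greater than $\varepsilon$. How large may $\mu$ be before the averaged diffusion gives a wrong answer?

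In the slow time, $f$ moves the actions with speed $\mu/\varepsilon$. The general averaging theorems (see [8], [11] and the references there) treat it as a part of the drift, so they need $\mu=O(\varepsilon)$. Dymov [7] reached $\mu=\sqrt\varepsilon$ for lattices of rotators having no resonances of the first order. In a related direction, De Roeck and Huveneers [5] bounded the equilibrium conductivity of a rotor chain with a noise as weak as any fixed power of the coupling.

Deterministic theory does not answer the question. The noise takes the trajectory off the KAM tori and carries it through resonances of all orders. By Nekhoroshev's theorem [14], if $h$ is steep, each orbit of $H$ changes its actions by at most $\mu^b$ during the time $\exp(\mu^{-a})$. But the noise keeps switching from one orbit to another, and these small changes might add up. Such enhancement of transport along resonances is known in physics as streaming [18]. Without steepness it spoils the approximation already at $\mu=\sqrt\varepsilon$ (Subsection 6.2).

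We prove that for steep $h$ the changes do not add up: *the diffusion approximation is valid for $\varepsilon\ge\exp(-\mu^{-a})$.* For quasi-convex $h$ we reach every $a$ below the classical Nekhoroshev exponent $1/(2n)$ of [12], [16]. For $n=3$ and bounded initial densities we show that the critical exponent is $1/2$.

The plan is as follows. We construct functions $J(x)$, defined across all resonances, such that $\{J,H\}$ is exponentially small and $J-I$ is small *together with its gradient* in $L^p$ (Sections 2 and 3). The second derivatives of $J$ are large, so Itô's formula alone is of no use. But the effect of the noise on a function can be bounded by first derivatives only, uniformly in the fast Hamiltonian drift (Section 4).

Several ideas are borrowed. Normal forms with smooth cutoffs of small divisors appear in [2], [5], and functions that are constant along resonant directions appear in [5]. The large first step of the iteration and the use of lattice volumes come from [16]. We use the forward-backward martingales of [13] and the uniform hypoelliptic estimates of [3]. That low-order resonances obstruct drift is the idea of [4], [20]. Our counterexample is a variant of Arnold's system [1].

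## 1. Formulation of the main results.

Let $n\ge2$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Fix an open ball $D\subset\mathbb R^n$ and $\sigma>0$, and let $D_\sigma$ be the real $\sigma$-neighborhood of $D$. The function $h$ is real-analytic, with a bounded holomorphic extension to the complex $\sigma$-neighborhood of $D$. We write $\omega=\nabla h$. The function $f$ is real-analytic, and it is holomorphic with $|f|\le\mu$ for $I$ in the same neighborhood and $|\operatorname{Im}\varphi|<\sigma$. It may depend on $\varepsilon$. We put $\{u,H\}=\overline\nabla H\cdot\nabla u$. Positive constants $c$, $C$ do not depend on $\varepsilon$, $\mu$, $f$.

**Condition $\star$.** The restriction of $h$ to every affine subspace of positive dimension has only isolated critical points in $D_\sigma$.

For $\omega\ne0$ this is Nekhoroshev's steepness [15]. It holds if $h$ is *quasi-convex*, by which we mean that $D^2h(\xi,\xi)>0$ in $D_\sigma$ for all $\xi\ne0$ with $\xi\cdot\omega=0$.

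We pass to the slow time and add a drift and a white noise to (0.1):
$$dX=\varepsilon^{-1}\bigl[\overline\nabla H(X)+\alpha(X,W)\bigr]dt+V_0(X)\,dt+\sum_{j\ge1}V_j(X)\circ dB_j,\qquad W_t=w(t/\varepsilon^2).\tag{1.1}$$
Here $w$ is a standard Wiener process on $\mathbb T^m$, and the $B_j$ are finitely many independent Wiener processes, independent of $w$. The fields $\alpha$, $V_j$ are given for all $x$ and are bounded together with all their derivatives, and $\int\alpha(x,w)\,dw=0$. Any of them may vanish. The distribution of $(X_0,W_0)$ is fixed and is concentrated on $D\times\mathbb T^n\times\mathbb T^m$.

**Condition $\star\star$.** At least one of the following holds.

(a) The distribution of $(X_0,W_0)$ has a bounded density.

(b) The Lie algebra generated by the fields $\partial/\partial w_i$, $V_j$ ($j\ge1$) and $\overline\nabla h+\alpha$ has full rank on $\overline D\times\mathbb T^n\times\mathbb T^m$.

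Let $U(x,w)$ be the solution of $\frac12\Delta_wU=-\alpha$ with mean zero in $w$, and let $L_0=V_0+\frac12\sum_{j\geq1} V_j^2$. For $F=F(I)$ put
$$LF=\bigl\langle\alpha\cdot\nabla(U\cdot\nabla F)+L_0F\bigr\rangle,\tag{1.2}$$
where $\langle\ \rangle$ is the average over $\varphi$ and $w$. For $L_0=0$ this is the operator of [9]. Its coefficients are bounded with all their derivatives, so its martingale problem is well posed even if it is degenerate [17].

Let $\tau$ be the time at which the action component $I_t$ of $X_t$ leaves $D$. Let $\tilde I_t$ be equal to $I_t$ up to $\tau$, and continued after $\tau$ as a diffusion with generator $L$.

**Theorem 1.1.** *Under Conditions $\star$ and $\star\star$ there is $a>0$ with the following property. If*
$$\varepsilon\to0,\qquad\mu\to0,\qquad\varepsilon\ge\exp(-\mu^{-a}),\tag{1.3}$$
*then, for every $T$, the process $\tilde I$ converges in distribution in $C[0,T]$ to the diffusion with generator $L$ and the same initial distribution. For quasi-convex $h$ every $a<1/(2n)$ has this property.*

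The reason is the following version of Nekhoroshev's theorem, in which the noise moves the actions by a distance of order one.

**Theorem 1.2.** *Under the same conditions and with the same $a$, there is $b>0$ such that for small $\varepsilon$ and $\mu$ with $\varepsilon\ge\exp(-\mu^{-a})$*
$$\mathrm E\max_{t\le T\wedge\tau}\Bigl|\varepsilon^{-1}\int_0^t\partial_\varphi f(X_s)\,ds\Bigr|\le C\mu^b.\tag{1.4}$$

Both theorems rest on a deterministic one.

**Theorem 1.3.** *Let Condition $\star$ hold and $2\le p<\infty$. There are $a,b>0$ such that for small $\mu$ there is a smooth map $J:D\times\mathbb T^n\to\mathbb R^n$ with*
$$\|J-I\|_\infty+\|\nabla(J-I)\|_p\le\mu^b,\qquad\|\{J,H\}\|_\infty\le\exp(-2\mu^{-a}).\tag{1.5}$$
*For quasi-convex $h$ one can take any $a<1/(2n)$, and also $\|\nabla J\|_\infty\le C$.*

The last theorem shows that the logarithmic scale in (1.3) is the true one.

**Theorem 1.4.** *Let $n=3$.*

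(i) *If $h$ is quasi-convex, $\omega\ne0$ in $D_\sigma$, and Condition $\star\star$(a) holds, then Theorems 1.1 and 1.2 hold with every $a<1/2$.*

(ii) *Let $h=\frac12(I_1^2+I_2^2)+I_3$, $\alpha=0$, $L_0=\frac12\Delta_x$. For some ball $D$ and some bounded initial density, the convergence in Theorem 1.1 fails along a sequence with $\varepsilon\to0$ and $\mu\le C|\log\varepsilon|^{-2}$.*

The assumptions on $h$ and $f$ remain true, with a smaller $\sigma$, for a ball slightly larger than $D$. We use this without further comment. Throughout, $\psi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ near $(-\infty,1]$ and to $0$ on $[2,\infty)$.

## 2. A normal form valid across the resonances.

**Lemma 2.1.** *Let $\Omega\subset\mathbb R^n$ be open and $r\le1$. Suppose that $h$ and $f$ are holomorphic, with $\|D^2h\|\le M$ and $|f|\le\mu$, for $I$ in the complex $r$-neighborhood of $\Omega$ and $|\operatorname{Im}\varphi|<\sigma$. Let $\theta=\mu/r^2$ be small enough, let $K\ge2$ be an integer, and put $\lambda=Mr\log(4K)$. Then there is a real-analytic symplectic change of variables $x=\Phi(\hat I,\hat\varphi)$ with the following properties.*

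(a) *On $\Omega\times\mathbb T^n$ we have $|\hat I-I|\le C\theta r/K$ and $|\nabla(\hat I-I)|\le C\theta/K$.*

(b) *On the same set, the vector $\{\hat I,H\}$ is within $Ce^{-cK}$ of the span of the vectors $k\in\mathbb Z^n$ with $|k|\le K$, $|k\cdot\omega(\hat I)|\le K\lambda$.*

(c) *There is a real-analytic $h_1(I)$, with $|h_1-h|\le C\mu$ in the complex $r/2$-neighborhood of $\Omega$, with the following property. If $I\in\Omega$ and $|k\cdot\omega(I)|\ge2K\lambda$ for all $0<|k|\le K$, then $|H\circ\Phi-h_1|\le Ce^{-cK}$ for $|\hat I-I|<r/4$, $|\operatorname{Im}\hat\varphi|<\sigma/8$.*

*All constants depend only on $n$, $\sigma$, $M$.*

**Proof.** For $0<t\le1$, let $\mathcal V_t$ be the product of the complex $tr$-neighborhood of $\Omega$ and $\{|\operatorname{Im}\varphi|<t\sigma/2\}$. For $u=\sum u_k(I)e^{ik\cdot\varphi}$ put $\|u\|_t=\sum e^{t\sigma|k|/2}\sup_{\mathcal V_t}|u_k|$. Then $\|f\|_1\le C\mu$. Cauchy's inequalities give, for $t<t',t''$,
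$$\|\{u,v\}\|_t\le\frac{C\,\|u\|_{t'}\|v\|_{t''}}{r\,(t'-t)(t''-t)}.\tag{2.1}$$
Summing the Lie series gives the usual consequence (compare [16]). If $\|S\|_t\le cr\delta^2$, the Hamiltonian flow $\Phi_S^s$, $|s|\le1$, maps $\mathcal V_{t-\delta}$ into $\mathcal V_t$, and $\|u\circ\Phi^s_S\|_{t-\delta}\le2\|u\|_t$.

We cut off the small divisors with the entire function $\chi(z)=\exp(1-\cosh z)$. Both $\chi(z)$ and $(1-\chi(z))/z$ are bounded for $|\operatorname{Im}z|\le1$. Put $\chi_k=\chi\bigl(k\cdot\omega/(MKr)\bigr)$ for $|k|\le K$, and $\chi_k=1$ for $|k|>K$. Define
$$\mathcal Pu=\sum\chi_ku_ke^{ik\cdot\varphi},\qquad\mathcal Su=\sum_{0<|k|\le K}\frac{1-\chi_k}{ik\cdot\omega}\,u_ke^{ik\cdot\varphi}.$$
For $|k|\le K$ we have $|\operatorname{Im}k\cdot\omega|\le MKr$ on $\mathcal V_1$. Hence $\|\mathcal Pu\|_t\le C\|u\|_t$ and $\|\mathcal Su\|_t\le C\|u\|_t/(Kr)$. For $S=\mathcal Su$ we have $\{h,S\}=\mathcal Pu-u$, so that
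$$(h+g+u)\circ\Phi^1_S=h+g+\mathcal Pu+u^+,\qquad u^+=\int_0^1\{g+su+(1-s)\mathcal Pu,\,S\}\circ\Phi_S^s\,ds.\tag{2.2}$$

We iterate (2.2), with $f_0=f$, $g_0=0$, $S_j=\mathcal Sf_j$, $g_{j+1}=g_j+\mathcal Pf_j$, $f_{j+1}=f_j^+$. The first step goes from $t=1$ to $t_1=3/4$. It gives $\|g_1\|_1\le C\mu$ and $\|f_1\|_{t_1}\le C\theta\mu/K\le\mu/K$.

Put $t_j=t_1-(j-1)/(4K)$, and suppose that $\|f_i\|_{t_i}\le2^{1-i}\mu/K$ for $1\le i\le j\le K$. Then $\|g_j-g_1\|_{t_j}\le C\mu/K$ and $\|S_j\|_{t_j}\le C\theta r/K^2$. Use one half of the gap $t_j-t_{j+1}$ for the bracket in (2.2), and the other half for the flow. Since $g_1$ is controlled up to $t=1$, its bracket loses only one factor $K$ in (2.1). Thus
$$\|f_{j+1}\|_{t_{j+1}}\le\frac Cr\Bigl(K\mu+K^2\frac\mu K\Bigr)\frac{\|f_j\|_{t_j}}{Kr}\le C\theta\|f_j\|_{t_j}\le\tfrac12\|f_j\|_{t_j}.$$
So for $\Phi=\Phi^1_{S_0}\circ\dots\circ\Phi^1_{S_K}$ and $u=f_0+\dots+f_K$ we get
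$$H\circ\Phi=h+\mathcal Pu+f_{K+1},\qquad\|u\|_{1/2}\le C\mu,\quad\|f_{K+1}\|_{1/2}\le2^{-K}\mu.\tag{2.3}$$

We have $\sum\|S_j\|_{1/2}\le C\theta r/K$. Hence $\Phi^{-1}$ is defined on $\mathcal V_{1/4}$ and moves the actions by at most $C\theta r/K$. With Cauchy's inequality this gives (a).

In (2.3), the remainder and the modes with $|k|>K$ are $O(e^{-cK})$ on $\mathcal V_{1/4}$. The same is true of the modes with $|\operatorname{Re}k\cdot\omega|\ge K\lambda$, since $|\chi_k|\le e^{1-K}$ for them. Every other mode contributes a multiple of $k$ to $\{\hat I,H\}=-\partial_{\hat\varphi}(H\circ\Phi)$. This proves (b), and it proves (c) with $h_1=h+u_0$. ∎

## 3. Flattening along the resonances. Proof of Theorem 1.3.

**Lemma 3.1.** *Let $2\le p<\infty$. In each of the two cases below there is a smooth map $\Psi:D\to\mathbb R^n$ such that*
$$D\Psi(I)\,k=0\quad\text{whenever }k\in\mathbb Z^n,\ |k|\le K,\ |k\cdot\omega(I)|\le K\lambda.\tag{3.1}$$

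(i) *The function $h$ is quasi-convex and $\lambda K^n$ is small. Then $|\Psi-\mathrm{id}|\le C\lambda K^n$, $|D\Psi|\le C$, and $\|D\Psi-\mathrm{Id}\|_p\le C(\lambda K^n)^{1/p}$.*

(ii) *Condition $\star$ holds, $K$ is large, and $\lambda\le K^{-N}$ for a suitable constant $N$. Then $\|\Psi-\mathrm{id}\|_\infty+\|D\Psi-\mathrm{Id}\|_p\le1/K$ and $|D\Psi|\le K^N$.*

Let us first derive Theorem 1.3. Use Lemma 2.1 with $r=C_1\sqrt\mu$ and $K=\lceil\mu^{-a'}\rceil$, where $C_1$ is large. Take $a'<1/(2n)$ in case (i), and $a'<1/(2N)$ in case (ii). Put $J=\Psi(\hat I)$. By (3.1) and Lemma 2.1(b),
$$|\{J,H\}|\le C\|D\Psi\|_\infty e^{-cK}.$$
For fixed $\varphi$ the map $I\mapsto\hat I$ is $C/K$-close to the identity in $C^1$. So the bounds on $\Psi$ give (1.5) for every $a<a'$.

It remains to prove Lemma 3.1. We work in a closed ball $D'\subset D_\sigma$ larger than $D$, with $\|D^2h\|\le M$ on it. Call a map *$\Lambda$-flat at $I$* if, in some neighborhood of $I$, it is constant on the segments parallel to the subspace $\Lambda$. It is enough to find a Lipschitz map $\Psi$, on a neighborhood of $\overline D$, that is $\mathbb Rk$-flat at the points named in (3.1). Mollifying it on a very small scale preserves (3.1) and the bounds.

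Let $\mathfrak L$ be the family of non-zero subspaces spanned by integer vectors of length at most $K$. For a rational subspace $\Lambda$, let $|\Lambda|$ be the covolume of $\Lambda\cap\mathbb Z^n$ in $\Lambda$, and $P_\Lambda$ the orthogonal projection onto $\Lambda$. Put
$$\kappa_\Lambda=|\Lambda|K^{-\dim\Lambda},\qquad q_\Lambda(I)=\kappa_\Lambda|P_\Lambda\omega(I)|.$$
Then $K^{-n}\le\kappa_\Lambda\le1$ for $\Lambda\in\mathfrak L$. For $k\ne0$ as in (3.1) we have $q_{\mathbb Rk}\le\lambda$.

**Lemma 3.2.** *For $\Lambda,\Lambda'\in\mathfrak L$ we have $\kappa_{\Lambda+\Lambda'}\le\kappa_\Lambda$ and $q_{\Lambda+\Lambda'}\le q_\Lambda+q_{\Lambda'}$.*

**Proof.** Adjoining an independent integer vector of length at most $K$ multiplies the covolume by at most $K$. This gives the first inequality.

Let $\Gamma=\Lambda\cap\Lambda'$, and let $g,d,d'$ be the dimensions of $\Gamma,\Lambda,\Lambda'$. Extend a basis of $\Gamma\cap\mathbb Z^n$ to bases of $\Lambda\cap\mathbb Z^n$ and $\Lambda'\cap\mathbb Z^n$. The exterior products of the three bases can be written as $\gamma$, $\gamma\wedge u$, $\gamma\wedge u'$, with $u$, $u'$ simple and orthogonal to $\Gamma$. By the remark above, $|u|\le K^{d-g}$ and $|u'|\le K^{d'-g}$.

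The simple integer multivector $\gamma\wedge u\wedge u'$ spans $\Lambda+\Lambda'$. Contract it with $\omega$:
$$\begin{aligned}|\Lambda+\Lambda'|\,|P_{\Lambda+\Lambda'}\omega|&\le|\iota_\omega(\gamma\wedge u)\wedge u'|+|\gamma\wedge u\wedge\iota_\omega u'|\\&\le|\Lambda|\,|u'|\,|P_\Lambda\omega|+|\Lambda'|\,|u|\,|P_{\Lambda'}\omega|.\end{aligned}$$
Now divide by $K^{d+d'-g}$. ∎

This subadditivity allows us to treat the subspaces one at a time.

**Lemma 3.3.** *Let $0<\lambda_d\le\lambda_d'$ and $\lambda_{d+1}\ge(M+3)\lambda_d'$. Suppose that for each $\Lambda\in\mathfrak L$, of dimension $d$, we have a Lipschitz map $\pi_\Lambda=\mathrm{id}+v_\Lambda$, where $v_\Lambda:D'\to\Lambda$ is small, such that*
$$v_\Lambda=0\text{ where }q_\Lambda>\lambda'_d,\qquad\kappa_\Lambda|v_\Lambda|\le\lambda'_d,\qquad\pi_\Lambda\text{ is }\Lambda\text{-flat where }q_\Lambda\le\lambda_d.\tag{3.2}$$
*Shrinking the ball slightly at each step, define*
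$$\Psi_{n+1}=\mathrm{id},\qquad\Psi_d=\Psi_{d+1}+\sum_{\dim\Lambda=d}(\Psi_{d+1}\circ\pi_\Lambda-\Psi_{d+1}).\tag{3.3}$$
*Then near each point at most one term of the sum is non-zero. Moreover, $\Psi_d$ is $\Lambda'$-flat at $I$ whenever $\Lambda'\in\mathfrak L$, $\dim\Lambda'\ge d$ and $q_{\Lambda'}(I)\le\lambda_d$.*

**Proof.** Assume the flatness statement for $d+1$. We claim that if $\dim\Lambda'\ge d$ and $q_{\Lambda'}(I)\le\lambda_d'$, then every term with $\Lambda\ne\Lambda'$ vanishes near $I$.

This is clear if $q_\Lambda(I)>\lambda'_d$. Otherwise $\Lambda''=\Lambda+\Lambda'$ has dimension greater than $d$, and $q_{\Lambda''}(I)\le2\lambda_d'$. For $I'$ near $I$, on the segment from $I'$ to $\pi_\Lambda(I')$ we have
$$q_{\Lambda''}\le3\lambda_d'+\kappa_{\Lambda''}M|v_\Lambda(I')|\le\lambda_{d+1}.$$
So $\Psi_{d+1}$ is constant on this segment. This proves the claim, and with it the first assertion.

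Now let $q_{\Lambda'}(I)\le\lambda_d$. Near $I$, the map $\Psi_d$ equals $\Psi_{d+1}$ if $\dim\Lambda'>d$, and it equals $\Psi_{d+1}\circ\pi_{\Lambda'}$ if $\dim\Lambda'=d$. Both are $\Lambda'$-flat at $I$. ∎

We shall take $\Psi=\Psi_1$, with $\lambda_1\ge\lambda$.

**Proof of Lemma 3.1(i).** By compactness there is $c>0$ such that, near $D'$,
$$|\xi|=1,\ |\xi\cdot\omega|\le c\quad\Longrightarrow\quad D^2h(\xi,\xi)\ge c.\tag{3.4}$$
The constants below depend on $h$ only through this $c$ and $M$.

If $|P_\Lambda\omega(I)|$ is small, $h$ is uniformly convex on $I+\Lambda$ in a fixed neighborhood of $I$. So it has a unique critical point $p_\Lambda(I)$ there. The map $p_\Lambda$ is $\Lambda$-flat, $|p_\Lambda(I)-I|\le C|P_\Lambda\omega(I)|$, and $|Dp_\Lambda|\le C$. Put
$$v_\Lambda=\psi(q_\Lambda/\lambda_d)\,(p_\Lambda-\mathrm{id}),\qquad\lambda_1=\lambda,\quad\lambda_d'=C\lambda_d,\quad\lambda_{d+1}=(M+3)\lambda_d'.$$
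On the support of the cutoff we have $|P_\Lambda\omega|\le2\lambda_d/\kappa_\Lambda\le C\lambda K^n$. Hence $v_\Lambda$ is well defined, (3.2) holds, $|v_\Lambda|\le C\lambda K^n$, and $|Dv_\Lambda|\le C$. Lemma 3.3 gives the first two bounds.

It remains to estimate the measure of the set where $\Psi\ne\mathrm{id}$. At a point of this set, $q_\Lambda\le C\lambda$ for some $\Lambda$. Consider the centered box in $\Lambda$ with half-side $K\kappa_\Lambda$ in the direction of $P_\Lambda\omega$, and $K$ in the other directions. Its volume is $2^{\dim\Lambda}|\Lambda|$. By Minkowski's theorem it contains an integer vector $k\ne0$, and then $|k|\le\sqrt nK$ and $|k\cdot\omega|\le Kq_\Lambda\le CK\lambda$.

Applying (3.4) along lines parallel to $k$, we see that the last inequality holds on a set of measure at most $CK\lambda/|k|$. The sum over $|k|\le\sqrt nK$ is at most $C\lambda K^n$. ∎

Without convexity, $\Lambda$ may be tangent to the resonance set, and $p_\Lambda$ need not exist. The next lemma replaces it.

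**Lemma 3.4.** *Under Condition $\star$ there is $N_0$ with the following property. For all small $\eta$ and every subspace $\Lambda\ne0$ there is a Lipschitz map $v:D'\to\Lambda$ with*
$$|v|\le\eta,\qquad\operatorname{Lip}(\mathrm{id}+v)\le\eta^{-N_0},\qquad\|(1+|Dv|)\mathbf 1_{v\ne0}\|_p\le\eta,$$
*such that $v=0$ where $|P_\Lambda\omega|>\eta$, and $\mathrm{id}+v$ is $\Lambda$-flat where $|P_\Lambda\omega|\le\eta^{N_0}$.*

**Proof.** We use the following facts on globally subanalytic sets and functions [6]. This class is closed under first-order definitions. Its sets have finite decompositions into $C^1$ cells, and the number of components in a family is bounded. Łojasiewicz's inequality holds. A positive function of one variable is asymptotic at $0$ to a constant times a power.

*Step 1.* Uniformly in $\Lambda$,
$$\operatorname{meas}\{I\in D':|P_\Lambda\omega|\le\delta\}\le C\delta^c.\tag{3.5}$$
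Indeed, let $\ell(\delta)$ be the greatest length of a segment in $D'$, with unit direction $e$, on which $|e\cdot\omega|\le\delta$. By compactness and Condition $\star$, $\ell(\delta)\to0$ as $\delta\to0$. So $\ell(\delta)\le C\delta^c$. On each line parallel to $e$, the set $\{|e\cdot\omega|\le\delta\}$ has a bounded number of components. Take $e\in\Lambda$ and apply Fubini's theorem.

*Step 2.* Fix $d=\dim\Lambda$. Write $\Lambda=O(\mathbb R^d\times0)$ with an orthogonal matrix $O$, and put $I=O(z,y)$, $u=(O,y)$. Let $R$ be the set of all $(u,z)$, with $O$ varying too, for which $I\in D'$ and $P_\Lambda\omega(I)=0$. It is compact and subanalytic. By Condition $\star$ its fibers over $u$ are finite. Hence every $C^1$ cell in $R$ is the graph of a $C^1$ function $z(u)$ over a submanifold.

There are compact subanalytic sets $R=R_1\supset\dots\supset R_{s+1}=\emptyset$ such that each $R_j\setminus R_{j+1}$ lies in one cell. To get $R_{j+1}$, write $R_j$ as a union of cells, drop one of top dimension, and take the closure of the union of the others. The closure adds only cells of lower dimension, so the procedure ends.

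The set $A_j(\rho)=\{\xi\in R_j:\operatorname{dist}(\xi,R_{j+1})\ge\rho/2\}$ is a compact part of a cell. So $z$ is a Lipschitz function of $u$ on it. The best Lipschitz constant is a subanalytic function of $\rho$. Hence, for small $\rho$, the set $A_j(\rho)$ lies in the graph of an everywhere defined $\rho^{-N_1}$-Lipschitz function of $u$.

*Step 3.* Put $\rho_{s+1}=\eta$ and $\rho_j=\rho_{j+1}^{N_2}$, with $N_2$ large. Let $A_j=A_j(\rho_{j+1})$, and let $g_j$ be the corresponding Lipschitz function. Define
$$T_j(u,z)=\Bigl(u,\ z+\psi\bigl(\operatorname{dist}((u,z),A_j)/\rho_j\bigr)(g_j(u)-z)\Bigr),\qquad\Theta_j=T_s\circ\dots\circ T_j.$$
The map $T_j$ is $C\rho_{j+1}^{-N_1}$-Lipschitz. It moves points by at most $C\rho_{j+1}^{-N_1}\rho_j\le\rho_{j+1}^2$.

We claim that $\Theta_j$ is locally independent of $z$ in the open $\rho_j$-neighborhood of $R_j$. Within distance $\rho_j$ of $A_j$ this is already true of $T_j$. Any other point of the neighborhood is within $\rho_{j+1}/2+\rho_j$ of $R_{j+1}$. So $T_j$ sends it into the open $\rho_{j+1}$-neighborhood of $R_{j+1}$, and the claim follows by downward induction on $j$.

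Now fix $O$, and let $\mathrm{id}+v$ be the map $\Theta_1$ written in the variable $I$. By Łojasiewicz's inequality, $\operatorname{dist}((u,z),R)\le C|P_\Lambda\omega|^c$. This gives the flatness statement for large $N_0$.

With $\Theta_{s+1}=\mathrm{id}$, the difference $\Theta_j-\Theta_{j+1}$ is $C\rho_{j+1}^{-sN_1}$-Lipschitz, and it vanishes unless $|P_\Lambda\omega|\le C\rho_j$. By (3.5), its gradient has $L^p$ norm at most $C\rho_{j+1}^{-sN_1}\rho_j^{c/p}$. For large $N_2$ all the remaining assertions follow. ∎

**Proof of Lemma 3.1(ii).** Put $\eta_{n+1}=1/K$ and $\eta_d=\eta_{d+1}^{N'}$. For $\dim\Lambda=d$, take $v_\Lambda$ from Lemma 3.4 with $\eta=\eta_d$. For large $N'$, Lemma 3.3 applies with $\lambda_d'=\eta_d$ and $\lambda_d=K^{-n}\eta_d^{N_0}$. It gives $\operatorname{Lip}\Psi_d\le\eta_d^{-nN_0}$ and $|\Psi_1-\mathrm{id}|\le n\eta_n$. The family $\mathfrak L$ has at most $CK^{n^2}$ elements, so by (3.3)
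$$\|D\Psi_d-D\Psi_{d+1}\|_p\le CK^{n^2}\eta_{d+1}^{-nN_0}\eta_d\le K^{-2}.$$
Finally, $\lambda_1$ and $\eta_1$ are fixed powers of $1/K$. ∎

Theorem 1.3 is proved.

## 4. Averaging. Proofs of Theorems 1.1 and 1.2.

We first change the system outside $D$, which does not affect the process before $\tau$. Multiply $H$, $\alpha$, $V_j$ by a cutoff in $I$ that equals $1$ near $\overline D$ and is supported in $D_\sigma$. Let $I$ vary on a large torus. Add independent white noises along the fields $\psi_0(I)\,\partial/\partial x_i$, where $\psi_0$ is smooth and vanishes exactly on $\overline D$, and include these fields among the $V_j$.

Now $Y_t=(X_t,W_t)$ is a diffusion on a torus, with generator
$$\mathcal L=\tfrac12\varepsilon^{-2}\Delta_w+\varepsilon^{-1}(\overline\nabla H+\alpha)\cdot\nabla+L_0.$$
If Condition $\star\star$(b) was assumed, it now holds on the whole torus.

For a smooth function $G(x)$, the part of its increment that is not due to $H$ is
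$$\mathcal N_t(G)=G(X_t)-G(X_0)-\varepsilon^{-1}\int_0^t\{G,H\}\,ds=\int_0^t(\varepsilon^{-1}\alpha\cdot\nabla G+L_0G)\,ds+\sum_{j\ge1}\int_0^tV_jG\,dB_j.\tag{4.1}$$

We need an almost invariant measure. Solve $\frac12\Delta_w\zeta=\operatorname{div}_x\alpha$, and let $\mathfrak m$ be the probability measure proportional to $e^{\varepsilon\zeta}dx\,dw$. Let $\mathsf A=\sum_{j\geq1} V_j\otimes V_j+\varepsilon^{-2}\mathrm{Id}_w$ be the diffusion matrix. Then $\mathcal L=\mathcal L_s+\mathsf b$, where
$$\mathcal L_s=\tfrac12\operatorname{div}_{\mathfrak m}(\mathsf A\nabla\,\cdot\,),\qquad\mathsf b=\varepsilon^{-1}\bigl(\overline\nabla H+\alpha,\,-\tfrac12\nabla_w\zeta\bigr)+V_0-\tfrac12\sum_{j\geq1}(\operatorname{div}_{\mathfrak m}V_j)V_j.$$
The terms of order $\varepsilon^{-1}$ in $\operatorname{div}_{\mathfrak m}\mathsf b$ cancel. Hence $|\operatorname{div}_{\mathfrak m}\mathsf b|\le c_0$ for a constant $c_0\ge1$.

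**Lemma 4.1.** *If $Y_0$ has distribution $\mathfrak m$, then for $2\le p<\infty$*
$$\Bigl(\mathrm E\max_{s\le t}|\mathcal N_s(G)|^p\Bigr)^{1/p}\le C\sqrt t\,e^{c_0t}\|\nabla G\|_p,\qquad\Bigl(\mathrm E\Bigl(\int_0^t|g(Y_s)|\,ds\Bigr)^p\Bigr)^{1/p}\le C\sqrt t\,e^{c_0t}\|g\|_p.$$

**Proof.** The adjoint of $\mathcal L$ in $L^2(\mathfrak m)$ is $\mathcal L_s-\mathsf b-\operatorname{div}_{\mathfrak m}\mathsf b$. Let $\hat{\mathrm P}$ be the law of the diffusion with generator $\mathcal L_s-\mathsf b$, started from $\mathfrak m$. By the Feynman–Kac formula, the law of $(Y_{t-s})_{s\le t}$ has density at most $e^{c_0t}$ with respect to $\hat{\mathrm P}$. Likewise, the distributions of both diffusions at times up to $t$ are at most $e^{c_0t}\mathfrak m$. This gives the second inequality.

Let $\vartheta$ be a smooth covector field. Add the Itô integrals of $\vartheta$ along the path $(Y_u)_{u\le s}$ and along its reversal. By Riemann sums, the result is $-\int_0^s\sum\mathsf A_{ij}\partial_i\vartheta_j\,du$. In the semimartingale decompositions of the two integrals, the terms with $\mathsf b$ cancel. We obtain
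$$\int_0^s\operatorname{div}_{\mathfrak m}(\mathsf A\vartheta)(Y_u)\,du=-M_s-(\hat M_t-\hat M_{t-s}).\tag{4.2}$$
Here $M$ is a martingale, and $\hat M$ is a $\hat{\mathrm P}$-martingale evaluated on the reversed path. The quadratic variation of each has density $\vartheta\cdot\mathsf A\vartheta$.

Take $\vartheta=\bigl(\nabla_xG,\,-\varepsilon\nabla_w(U\cdot\nabla G)\bigr)$. Then
$$\tfrac12\operatorname{div}_{\mathfrak m}(\mathsf A\vartheta)=\varepsilon^{-1}\alpha\cdot\nabla G+L_0G+O(|\nabla G|),\qquad\vartheta\cdot\mathsf A\vartheta\le C|\nabla G|^2.$$
Now apply the Burkholder–Davis–Gundy inequality to the martingales in (4.1) and (4.2). ∎

**Lemma 4.2.** *Under Condition $\star\star$ there is $p<\infty$, equal to $2$ in case (a), such that for all small $\varepsilon$ and $\mu$*
$$\mathrm E\max_{t\le T}|\mathcal N_t(G)|\le C\|\nabla G\|_p,\qquad\mathrm E\int_0^T|g(Y_s)|\,ds\le C\|g\|_p.\tag{4.3}$$

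**Proof.** Case (a) follows at once from Lemma 4.1.

In case (b) we use Hörmander's inequality [10], in the uniform form given in [3]. Let $Z_0,\dots,Z_k$ be smooth fields on a torus that, together with their brackets up to some length, span every tangent space. Put $\|u\|_{\mathcal X}=\|u\|_2+\sum_{j\ge1}\|Z_ju\|_2$. Then for smooth $u$
$$\|u\|_{H^s}\le C\bigl(\|u\|_{\mathcal X}+\|Z_0u\|_{\mathcal X^*}\bigr).\tag{4.4}$$
The constants $s>0$ and $C$ depend on the fields only through their number, the length of the brackets, a lower bound for the spanning determinants, and bounds on finitely many derivatives.

Take $Z_0=\overline\nabla H+\alpha+\varepsilon V_0$, the other fields being $\partial/\partial w_i$ and $V_j$. Then $s$ and $C$ are uniform for small $\varepsilon$, $\mu$.

Let $\beta\ge\beta_0=4c_0$, let $g$ be smooth, and put $u=(\beta-\mathcal L)^{-1}g$. The function $u$ is smooth by hypoellipticity. Integrating the equation against $u\,d\mathfrak m$ gives
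$$\beta\|u\|_2+\varepsilon^{-1}\|\nabla_wu\|_2+\sum_{j\geq1}\|V_ju\|_2\le C\|g\|_2.$$
Therefore
$$Z_0u=\varepsilon(\beta u-g)-\tfrac12\varepsilon^{-1}\Delta_wu-\tfrac12\varepsilon\sum_{j\geq1} V_j^2u$$
has $\mathcal X^*$ norm at most $C\|g\|_2$. By (4.4) and Sobolev's inequality, the Markov operator $Q_\beta=\beta(\beta-\mathcal L)^{-1}$ satisfies $\|Q_\beta g\|_{2\gamma}\le C\beta\|g\|_2$ for some $\gamma>1$. Applying this to $|g|^{q/2}$ and using Jensen's inequality, we get
$$\|Q_\beta g\|_{\gamma q}\le(C\beta)^{2/q}\|g\|_q,\qquad q\ge2.\tag{4.5}$$

Let $e_0,e_1,\dots$ be independent exponential times with rates $\beta_i=2^i\beta_0$, independent of the process. Put $t_j=\sum_{i\ge j}e_i$. Apply (4.5) successively with $\beta=\beta_{j+i}$ and $q=p\gamma^i$, $i=0,1,\dots$ For continuous $g$ the function $y\mapsto\mathrm E_y\,g(Y_{t_j})$ is continuous, so in the limit we obtain
$$\sup_y|\mathrm E_y\,g(Y_{t_j})|\le C\,2^{j\nu/p}\|g\|_p,\qquad\nu=2\gamma/(\gamma-1).$$
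The bound extends to bounded measurable $g$. The Markov property at $t_{j+1}$ and Lemma 4.1 now give
$$\mathrm E\max_{t_{j+1}\le t\le t_j}|\mathcal N_t(G)-\mathcal N_{t_{j+1}}(G)|\le C\,2^{j\nu/p}\,2^{-j/2}\|\nabla G\|_p.$$
For $p>2\nu$ these bounds are summable, and $t_j\to0$ almost surely. The interval $[t_0,t_0+T]$ is treated in the same way. This proves the first inequality in (4.3), and the same argument proves the second. ∎

**Proof of Theorem 1.2.** Take $p$ from Lemma 4.2 and $J$ from Theorem 1.3. For a smooth function $F(I)$ put $G=F(J)-F(I)$, cut off outside $\overline D$. Then $\|G\|_\infty+\|\nabla G\|_p\le C\mu^b$. For $t\le\tau$, the definition of $\mathcal N_t(G)$ reads
$$\varepsilon^{-1}\int_0^t\{F(I),H\}\,ds=\varepsilon^{-1}\int_0^t\{F(J),H\}\,ds-G(X_t)+G(X_0)+\mathcal N_t(G).$$
The first term on the right is $O(\exp(-\mu^{-a}))$. By (4.3),
$$\mathrm E\max_{t\le T\wedge\tau}\Bigl|\varepsilon^{-1}\int_0^t\{F(I),H\}\,ds\Bigr|\le C\mu^b.\tag{4.6}$$
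For the coordinate functions $F$ this is (1.4). ∎

**Lemma 4.3.** *If $g(x,w)$ is smooth and $\langle g\rangle=0$, then $\mathrm E\max_{t\le T\wedge\tau}|\int_0^tg(Y_s)\,ds|\to0$ as $\varepsilon,\mu\to0$.*

**Proof.** If $g$ has mean zero in $w$, solve $\frac12\Delta_wu=g$ and apply Itô's formula to $\varepsilon^2u$. This gives the bound $O(\varepsilon)$. So we may assume that $g=g(I,\varphi)$.

By (3.5), each set $\{k\cdot\omega=0\}$, $k\ne0$, has measure zero. Hence $g$ can be approximated in $L^p(D\times\mathbb T^n)$ by finite sums of terms $g_k(I)e^{ik\cdot\varphi}$, where $g_k$ is smooth and compactly supported in $D\setminus\{k\cdot\omega=0\}$. By (4.3) it is enough to consider one such term.

This term equals $\{u,H\}+O(\mu)$, where $u=g_ke^{ik\cdot\varphi}/(ik\cdot\omega)$. Finally,
$$\int_0^t\{u,H\}\,ds=\varepsilon\bigl(u(X_t)-u(X_0)-\mathcal N_t(u)\bigr),$$
and we use (4.3) again. ∎

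**Proof of Theorem 1.1.** For a smooth function $F(I)$ we have, over $D$,
$$\mathcal L(F+\varepsilon U\cdot\nabla F)=\varepsilon^{-1}\{F,H\}+(\overline\nabla h+\alpha)\cdot\nabla(U\cdot\nabla F)+L_0F+O(\varepsilon+\mu).$$
The average of the two middle terms is $LF$. By Itô's formula, (4.6) and Lemma 4.3,
$$F(I_{t\wedge\tau})-F(I_0)-\int_0^{t\wedge\tau}LF(I_s)\,ds=M_t+r_t.$$
Here $\mathrm E\max_{t\le T}|r_t|\to0$, and $M$ is a continuous martingale whose quadratic variation has a uniformly bounded density.

After $\tau$, the process $\tilde I$ solves the martingale problem for $L$ exactly. Taking the coordinate functions for $F$, we see that the distributions of $\tilde I$ are tight. Taking $F\in C_c^\infty$, we see that every limit solves the martingale problem for $L$. This solution is unique. ∎

## 5. Three degrees of freedom. Proof of Theorem 1.4.

**5.1. Proof of (i).** By Section 4 it is enough to prove (1.5) with $p=2$, for every $a<1/2$. We shall cut the low-order resonances into short pieces and make $J$ a function of the energy on each piece.

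Let $K=\lceil\mu^{-\delta}\rceil$ with $\delta$ small, and put $y_0=\omega/|\omega|$. By quasi-convexity, $\Xi=(h,y_0)$ is a local diffeomorphism into $\mathbb R\times S^2$. We write $\Xi^{-1}$ for the branch of the inverse with values near the current $I$, extended to a neighborhood of the sphere by radial projection. Let $\mathcal W\subset S^2$ be the union of the great circles orthogonal to the integer vectors $k$ with $0<|k|\le K$.

*Step 1: integrals away from $\mathcal W$.* Apply Lemma 2.1 with $r=C_1\sqrt\mu$. We have $\|D^2(h_1-h)\|\le C\theta$, so for large $C_1$ the function $h_1$ satisfies (3.4) uniformly in $\mu$.

Away from the resonances, Lemma 2.1(c) leaves a perturbation of $h_1$ that is smaller than every power of $\mu$. Apply Lemma 2.1 there a second time, with $\mu^4$ and $\lceil1/\mu\rceil$ in the roles of $r$ and $K$. The second change of actions is smaller in $C^1$ than every power of $\mu$, so we can cut it off near the resonances. Compose the result with the map of Lemma 3.1(i) for $h_1$ and these parameters.

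We obtain a smooth map $J_1$ with
$$|J_1-I|\le C\sqrt\mu,\qquad|\nabla J_1|\le C,\qquad\|\nabla(J_1-I)\|_2\le C/K.$$
The function $y=y_0(J_1)$ satisfies
$$|\{y,H\}|\le Ce^{-c/\mu}\quad\text{where }\operatorname{dist}(y,\mathcal W)\ge K^2\sqrt\mu.\tag{5.1}$$

*Step 2: cutting $\mathcal W$.* Let $\rho=K^{-10}$. The plane of each circle contains two independent integer vectors of length at most $K$. So we can choose a set $\mathcal E\subset\mathcal W$ of at most $CK^3/\rho$ points $l/|l|$, with $l\in\mathbb Z^3$ and $|l|\le CK^{11}$, that contains all intersections of the circles and cuts $\mathcal W$ into arcs $\gamma$ of length at most $\rho$.

Distinct circles meet at angles of at least $K^{-2}$. Hence the sets
$$\{y\notin\mathcal E:K^3\operatorname{dist}(y,\gamma)\le2\operatorname{dist}(y,\mathcal E)\}$$
are disjoint. They lie within $2\rho$ of $\mathcal E$. Using a cutoff in each of them, we construct a smooth map $\pi:S^2\setminus\mathcal E\to\mathbb R^3$. It is the identity outside these sets, it equals a chosen point of $\gamma$ where $K^3\operatorname{dist}(y,\gamma)\le\operatorname{dist}(y,\mathcal E)$, and
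$$|\pi-\mathrm{id}|\le C\rho,\qquad|D(\pi-\mathrm{id})|\le CK^3\rho/\operatorname{dist}(y,\mathcal E).$$

*Step 3: integrals near $\mathcal E$.* Put $d=K^{12}\sqrt\mu$. Apply Lemma 2.1 to $H$ with $r=d$, and with $K'=\lceil K^{-24}\mu^{-1/2}\rceil$ in the role of $K$. The resulting $\hat I$ satisfies $|\hat I-I|=o(d^2)$ and $|\nabla(\hat I-I)|\le Cd$.

Let $e=l/|l|\in\mathcal E$, and consider the region $|y-e|\le C_2d$, where $C_2$ is a large constant. If $|k|\le K'$ and $k\cdot l\ne0$, then in this region
$$|k\cdot\omega(\hat I)|\ge c/|l|-CK'd>K'Md\log(4K').$$
By Lemma 2.1(b), the function
$$s_e=e\cdot\bigl(\Xi^{-1}(H,e)-\hat I\bigr)$$
satisfies $|\{s_e,H\}|\le Ce^{-cK'}$ there.

If $H$ and $\hat I$ are replaced by $h$ and $I$, then $s_e$ becomes the distance from $I$ to the plane with normal $e$ tangent to its energy surface. By quasi-convexity this distance is comparable with $|y_0-e|^2$, and its gradient is $O(d)$. Hence $\psi_e=\psi(s_e/d^2)$ equals $1$ for $|y-e|\le cd$, vanishes near the boundary of the region, and has gradient $O(1/d)$. Extend it by zero. Points of $\mathcal E$ are at least $cK^{-22}\gg d$ apart, so the supports of the $\psi_e$ are disjoint.

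*Step 4.* Put
$$y^\flat=\pi(y)+\sum_{e\in\mathcal E}\psi_e\cdot(e-\pi(y)),\qquad J=\Xi^{-1}(H,y^\flat).$$
Where (5.1) does not apply, either some $\psi_e$ equals $1$, or $\pi(y)$ is locally constant, because $K^5\sqrt\mu\ll d$. Therefore $|\{J,H\}|\le\mu^{-C}e^{-cK'}$.

Next, $|y^\flat-y|\le C\rho$. The gradient of $y^\flat-y$ vanishes for $\operatorname{dist}(y,\mathcal E)>2\rho$, and elsewhere it is at most $CK^3\rho/\max(d,\operatorname{dist}(y,\mathcal E))$. Since $|y-y_0|\ll d$, integration in the coordinates $\Xi$ gives
$$\|\nabla(y^\flat-y)\|_2^2\le C\,\frac{K^3}\rho\,K^6\rho^2\,|\log\mu|=CK^{-1}|\log\mu|.$$
As $I=\Xi^{-1}(h,y_0)$, this proves (1.5) with $p=2$ for every $a<\frac12-24\delta$. ∎

**5.2. Proof of (ii).** Denote the actions by $(p,I,E)$ and the angles by $(q,\theta_1,\theta_2)$. For a large integer $N$ put
$$H=\tfrac12(p^2+I^2)+E+N^{-2}(\cos q-1)+\nu\sin^{2N}(q/2)\,(\cos\theta_1+\cos\theta_2),$$
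$$\nu=\exp(-c_1N),\qquad\delta_1=\nu^5,\qquad\delta_2=\delta_1^{36},\qquad\varepsilon=\delta_2^{c_2},$$
where $c_1,c_2$ are large constants. With $\sigma=1$ we have $\mu\le CN^{-2}\le C|\log\varepsilon|^{-2}$.

We write $u\lesssim v$ if $u\le\exp(cN)\,v$ for large $N$, with $c$ independent of $c_1$, $c_2$ and of the constant $\rho$ below. In Steps 1–4, $O(\cdot)$ has the same meaning. The variable $E$ does not affect the others, and we drop it.

Take $u_0\in C_c^\infty(\mathbb R^2)$ such that $u_0(0,I)$ is not constant on $(2,3)$. Put $F=u_0-\frac12\Delta u_0$ and $u(x)=\int_0^\infty\exp(-t)\,\mathrm E_xF(p_t,I_t)\,dt$. Then $u-\varepsilon^{-1}Zu-\frac12\Delta u=F$, where $Z=\overline\nabla H$. The maximum principle and the energy estimate give
$$\|u\|_\infty+\|u\|_{H^1}\le C,\qquad\|Zu\|_{H^{-1}}\le C\varepsilon.\tag{5.2}$$
Suppose that the convergence in Theorem 1.1 held for all balls and all bounded densities. Then $u\to u_0$ weakly in $H^1$. We shall deduce that $u_0(0,I)$ is constant on $(2,3)$.

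*Step 1: the return map.* Multiply the last term of $H$ by a cutoff that vanishes for $|q|\le2\rho$ and equals $1$ for $3\rho\le|q|\le\pi$. For a small enough constant $\rho$ this changes $Z$ by less than $\varepsilon$. So (5.2) holds for the modified field, which we use from now on.

Consider the section $\{q=q_0,\ p>0\}$. By Fubini's theorem we can choose $q_0\in(\rho,2\rho)$ so that the restriction $v$ of $u$ to it has $H^1$ norm bounded independently of $N$. On the section we use the coordinates
$$e=\tfrac12p^2+N^{-2}(\cos q-1),\qquad z=(I,\theta_1,\theta_2),\qquad|e|<N^{-3},\quad1<I<4.$$
Here the angles are read off at the moment when the orbit with $\nu=0$ reaches $q=\pi$.

For $\nu=0$ and $e>0$ the return map is
$$\mathcal T(e,z)=(e,R_{T(e)}z),\qquad R_T(I,\theta_1,\theta_2)=(I,\theta_1+IT,\theta_2+T).$$
The period of the pendulum satisfies $T(e)=N|\log(N^2e)|$ up to an error $CN$, and $T'(e)\sim-N/e$. Let $e(T)$ be the inverse function, and put $T_i=T(\delta_i)$.

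For $\nu\ne0$ the return map is $\mathcal T\circ\mathcal K$. The map $\mathcal K$ follows $Z$ to $q=2\pi-q_0$ and then goes back to $q=q_0$ along the flow with $\nu=0$. This passage takes time at most $CN$, and the variational equations along it have polynomial bounds in $N$. So $\mathcal K=\mathrm{id}+\nu\kappa+O(\nu^2)$ in $C^2$, with $\|\kappa\|_{C^2}\lesssim1$.

On the separatrix, $\sin(q/2)=\operatorname{sech}(t/N)$. Integrating $\dot I$ and $\dot E$ along it, and using conservation of $H$, we can take
$$\kappa_I(0,z)=A(I)\sin\theta_1,\qquad\kappa_e(0,z)=-IA(I)\sin\theta_1-A(1)\sin\theta_2,\tag{5.3}$$
$$A(I)=\int_{\mathbb R}\operatorname{sech}^{2N}(t/N)\cos(It)\,dt=N\,2^{2N-1}\frac{|\Gamma(N+iNI/2)|^2}{\Gamma(2N)}.$$
By the product formula for $\Gamma$, the function $A$ is positive and decreasing on $[1,4]$. There $A$, $1/A$ and their first two derivatives are $O(1)$.

We claim that
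$$\|v\circ\mathcal T-v\circ\mathcal K^{-1}\|_{L^2(\delta_2/2<e<2\delta_1)}\le\delta_2^{-C}\varepsilon^{1/3},\tag{5.4}$$
with $C$ independent of $c_2$. Parametrize the orbit from $\mathcal K^{-1}(e,z)$ to $\mathcal T(e,z)$ by the fraction $s\in[0,1]$ of the return time. This change of variables and its local inverse have $C^2$ norms at most $\delta_2^{-C}$. Indeed, the time is at most $CN|\log\delta_2|$, and the expansion rate is at most $C/N$. So in the new variables (5.2) holds with $\delta_2^{-C}$ in place of $C$.

Mollify $u$ on a scale $\eta$. The mollified values at $s=\eta$ and $s=1-\eta$ differ in $L^2$ from the traces at $s=0$ and $s=1$ by at most $\delta_2^{-C}\sqrt\eta$. They differ from each other by at most $\delta_2^{-C}\varepsilon/\eta$. Taking $\eta=\varepsilon^{2/3}$ gives (5.4).

*Step 2: the trace on the separatrix.* Let $v_0=v(0,\cdot)$, and let $\phi(I)$ be the mean of $v_0$ over the angles. We have $u\to u_0$ in $L^2_{\rm loc}$. Apply the trace inequality first on the section and then on $\{e=0\}$. It shows that $\phi\to u_0(0,\cdot)$ in $L^2$. Moreover,
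$$\|v_0\|_{H^{1/2}}\lesssim1,\qquad\Bigl\|\sup_{|e|\le\delta}|v(e,\cdot)-v_0|\Bigr\|_2\lesssim\sqrt\delta.\tag{5.5}$$
The same bounds hold for $v\circ\mathcal K^{-1}$ and its trace at $e=0$.

By (5.4) and (5.5), $v_0\circ R_T$ differs from that trace by $O(\sqrt{\delta_2})$ in mean square over $T\in[T_2,T_2+1]$. The trace does not depend on $T$. For the Fourier coefficients $v_{0,k}$ in the angles this means that
$$\sum_k\int|v_{0,k}(I)|^2\min(1,|k_1I+k_2|^2)\,dI\lesssim\delta_2.$$
Treat separately the modes with $|k|>\ell$, and the values of $I$ with $|k_1I+k_2|<\eta$. Since $v_0$ is bounded, we get $\|v_0-\phi\|_2^2\lesssim\ell^{-1}+\ell^2\eta+\delta_2\eta^{-2}$. With $\ell=\delta_2^{-1/9}$ and $\eta=\delta_2^{1/3}$,
$$\|v_0-\phi\|_2\lesssim\delta_2^{1/18}.\tag{5.6}$$

*Step 3: one loop near the homoclinic orbits.* Choose $(I,\theta_1,T,e^-)$ at random, uniformly in
$$[2,3]\times[0.1,0.2]\times[T_1,T_1+1]\times[0,\delta_2].$$
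Define $\theta_2\in(-1,1)$ by requiring that, for $z=(I,\theta_1,\theta_2)$, the point $\mathcal K(e^-,z)$ have the form $(e(T),z^+)$. By (5.3) there is exactly one such $\theta_2$. As a function of $(I,\theta_1,T)$, it differs in $C^1$ by $O(\nu)$ from
$$\theta_2^0=-\arcsin\bigl(IA(I)\sin\theta_1/A(1)\bigr),$$
and $|\partial\theta_2/\partial T|\gtrsim\delta_1$. So the density of $z$ is $O(1/\delta_1)$, and the density of $(e(T),z^+)$ is $O(1/(\delta_1\delta_2))$.

In contrast, the density of $R_Tz^+$ is $O(1)$. Indeed, for fixed $e^-$ the map $(I,\theta_1,T)\mapsto R_Tz^+$, lifted to $\mathbb R^3$, is $O(\nu)$-close in $C^1$ to $(I,\theta_1+IT,\theta_2^0+T)$. The latter map has an inverse with Lipschitz constant $O(1)$, because $\partial_{\theta_1}(\theta_1-I\theta_2^0)\ge1$. Its image has diameter $O(1)$.

Let $I^+$ be the action component of $z^+$. Compare successive terms of the list
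$$\phi(I),\quad v_0(z),\quad v(e^-,z),\quad v(e(T),R_Tz^+),\quad v_0(R_Tz^+),\quad\phi(I^+).$$
Use (5.6), (5.5), (5.4), (5.5), (5.6), in this order, together with the density bounds. For large $c_2$ this gives
$$\mathrm E|\phi(I^+)-\phi(I)|\lesssim\delta_1^{-1}\delta_2^{1/18}+\delta_2^{-C}\varepsilon^{1/3}+\sqrt{\delta_1}\lesssim\nu^2.$$

*Step 4.* Fix $(\theta_1,T,e^-)$ for which $\int_2^3|\phi(I^+)-\phi(I)|\,dI\lesssim\nu^2$. By (5.3), $I^+=I+\nu A(I)\sin\theta_1+O(\nu^2)$ in $C^1$. For $g\in C_c^\infty(2,3)$ a change of variable gives
$$\int\frac{g(I)}{A(I)\sin\theta_1}\bigl(\phi(I^+)-\phi(I)\bigr)dI=-\nu\int g'\phi\,dI+O(\nu^2).$$
Hence $|\int g'\phi\,dI|\lesssim\nu$, which tends to zero if $c_1$ is large. In the limit, $\int g'(I)u_0(0,I)\,dI=0$ for all $g$. This contradicts the choice of $u_0$. ∎

## 6. Examples and related problems.

**6.1.** Consider $n$ weakly coupled rotators with Langevin thermostats, in the original time:
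$$d\varphi_j=I_j\,dt,\qquad dI_j=-\mu\,\partial_jV(\varphi)\,dt-\varepsilon I_j\,dt+\sqrt{2\varepsilon T_j}\,dB_j.$$
Here $V$ is analytic and $T_j>0$. The function $h=|I|^2/2$ is convex. Condition $\star\star$(b) holds because $[\partial/\partial I_j,\overline\nabla h]=\partial/\partial\varphi_j$. Apply Theorem 1.1 in larger and larger balls. It shows that, from every initial point, $I(t/\varepsilon)$ converges to $n$ independent Ornstein–Uhlenbeck processes if $\mu\le|\log\varepsilon|^{-A}$ with $A>2n$.

**6.2.** Smallness of the resonance set cannot replace Condition $\star$. Let $h=I_1I_2$, $f=\sqrt\varepsilon\cos\varphi_1$, $\alpha=0$, $L_0=\frac12\Delta_I$. The resonances are straight lines, and Condition $\star\star$(b) holds. Start from $I=0$, with $\varphi_1$ uniformly distributed. Then
$$I_1(t)=B_1(t)+\operatorname{Im}\zeta_t,\qquad\zeta_t=\varepsilon^{-1/2}\int_0^te^{i\varphi_1(s)}ds,\qquad\dot\varphi_1=I_2/\varepsilon,$$
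and $\zeta$ is independent of $B_1$. For any starting value $y$ of $I_2$, a Gaussian computation gives
$$\mathrm E|\zeta_t|^2=2\int_0^t\!\int_0^{(t-s)/\varepsilon}\cos(yz)\,e^{-sz^2/2-\varepsilon z^3/6}\,dz\,ds\le2\sqrt{2\pi t}.$$
For $y=0$ equality holds in the limit $\varepsilon\to0$. The bound is uniform in the starting point, so by the John–Nirenberg inequality all moments of $\zeta_1$ stay bounded. Hence every limit of $I_1(1)$ has second moment $1+\sqrt{2\pi}$, whereas averaging predicts $1$.

**6.3.** We have not found the critical exponent for $n\ge4$, nor for arbitrary initial points when $n=3$. For quasi-convex $h$ with $\omega\ne0$ and bounded initial densities, Theorem 1.4 and the deterministic result of [20] suggest the value $1/(2(n-2))$. It would also be interesting to identify the limiting process beyond the threshold, and to treat integrable systems with separatrices, where the limit should live on an open book as in [9].
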